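\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\SL}{\overline{sl}}
\newcommand{\ind}{\mathrm{ind}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A formula for the braid index of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the maximal self linking number and the braid index of every alternating link in terms of simple closed curves of polynomial length drawn across its diagram. The key ingredient is a spiral normal form for the dividing curve of the projection sphere. We also reduce the Murasugi--Przytycki conjecture to a combinatorial question about these curves.
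\end{abstract}

\maketitle

\section{Introduction}

\subsection{The braid index of an alternating link}

Throughout this paper, $D\subset S^2$ is a connected oriented alternating diagram of a link $L$, with $c\geq1$ crossings, $s$ Seifert circles and writhe $w$. Denote by $b(L)$ the braid index of $L$, by $\SL(L)$ its maximal self linking number, and by $D^*$, $L^*$ the mirror images.

The Morton--Franks--Williams inequality \cite{FW,Mo} and Wu's colored versions of it \cite{Wu} bound $\SL(L)$ from above and $b(L)$ from below. The two problems are tied by the generalized Jones Conjecture, proved by Dynnikov, Prasolov \cite{DP} and by LaFountain, Menasco \cite{LM}. It gives
\begin{equation}\label{eq-jones}
2b(L)=-\SL(L)-\SL(L^*).
\end{equation}

Yamada's algorithm \cite{Ya} shows that $\SL(L)\geq w-s$ and $b(L)\leq s$. The Morton--Franks--Williams inequality determines $b(L)$ for two-bridge links and fibered alternating links \cite{Mu}, for alternating diagrams in which no two Seifert circles share exactly one crossing \cite{DHL}, and for further families including alternating Montesinos links \cite{DEHL}. But Murasugi and Przytycki \cite{MP} found alternating links for which it is not sharp.

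They proposed a formula for the general case. Recall that the Seifert graph has a vertex for each Seifert circle and an edge for each crossing. A set of edges is \emph{cyclically independent} if it contains fewer than half of the edges of every cycle. Let $\ind_\pm(D)$ be the largest size of a cyclically independent set of crossings of sign $\pm$, and put $\ind(D)=\ind_+(D)+\ind_-(D)$. By Traczyk \cite{Tr1}, this agrees with the index defined in \cite{MP}. One has
\begin{equation}\label{eq-MP}
b(L)\leq s-\ind(D).
\end{equation}
(See \cite{MP}, and \cite{St,Tr2} for corrections to the original argument.) The Murasugi--Przytycki conjecture says that \eqref{eq-MP} is an equality.

\subsection{A formula for the braid index}

We obtain an exact combinatorial formula for all alternating links. It involves a different index, which we now define.

Let $\Gamma\subset S^2$ be an oriented simple closed curve that is transverse to $D$ and misses the crossings. Denote by $R_+$ and $R_-$ the disks on its left and right. A \emph{chord} of an oriented curve is a subarc between consecutive intersections with $\Gamma$. Such an intersection is an \emph{entry} if the curve passes from $R_-$ to $R_+$, and an \emph{exit} otherwise. For an oriented simple closed curve $C$, let $\Delta_C$ be the disk on its left, and put
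\[
p(C)=\chi(\Delta_C\cap R_+),\qquad P(\Gamma)=\sum_{\text{Seifert circles }C}p(C).
\]
If $C$ meets $\Gamma$, then $p(C)\geq1$ is the number of components of $\Delta_C\cap R_+$.

\begin{definition}
Suppose that an oriented arc crosses three strands $\ell_1r_1$, $\ell_2r_2$, $\ell_3r_3$ of $\Gamma$ in this order, with the ends $\ell_i$ on its left. The \emph{lower slide} and the \emph{upper slide} along the arc replace these strands, in a thin neighborhood of the arc, by
\[
r_1r_2,\ \ell_2\ell_3,\ \ell_1r_3\quad\text{(lower)},\qquad\qquad
\ell_1\ell_2,\ r_2r_3,\ r_1\ell_3\quad\text{(upper)}.
\]
Afterwards, the arc meets the curve once. The curve may become disconnected.
\end{definition}

\begin{definition}\label{def-scheme}
A \emph{scheme} on $D$ consists of a curve $\Gamma$ as above and, for each crossing $e$, a \emph{depth} $q_e\geq0$ and an arc $u_e$ of the understrand through $e$. We require:
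\begin{enumerate}[1.]
\item The arcs $u_e$ are disjoint, and $u_e$ passes through no other crossing.
\item The arc $u_e$ meets $\Gamma$ in points $x_{-q_e-1},\dots,x_{q_e+1}$ in this order, the first and last being its ends. The crossing lies between $x_{-1}$ and $x_1$.
\item The point $x_0$ is an exit if $e$ is negative, and an entry if $e$ is positive.
\end{enumerate}
For $i=1,\dots,q_e$ in turn, the \emph{$i$-th slide at $e$} is the lower slide along $[x_{-i},x_i]$. The scheme is \emph{tight} if, for all integers $0\leq j_e\leq q_e$, performing the first $j_e$ slides at each $e$ leaves the curve connected.

Let $\kappa_e$ be the number of exits among $x_0,\dots,x_{q_e-1}$. Thus $\kappa_e=\lceil q_e/2\rceil$ if $e$ is negative and $\kappa_e=\lfloor q_e/2\rfloor$ if $e$ is positive. The \emph{gain} of the scheme is
\begin{equation}\label{eq-gain}
g=s-P(\Gamma)+\sum_e\kappa_e .
\end{equation}
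\end{definition}

Denote by $\iota(D)$ the supremum of the gains of the tight schemes on $D$.

\begin{theorem}\label{thm-main}
For every connected alternating diagram $D$,
\[
\SL(L)=w-s+2\iota(D),\qquad\qquad b(L)=s-\iota(D)-\iota(D^*).
\]
Moreover, $\iota(D)$ is attained by a tight scheme with $\kappa_e\leq s$ for all $e$ and with $\#(\Gamma\cap D)=O(s^2c)$.
\end{theorem}

Ito \cite{Ito} proved that the braid index is computable, by testing a finite list of closed braids for equivalence to the given link. He asked for an algorithm that avoids link recognition, and for the complexity of the problem. For alternating diagrams, we get such an algorithm and an upper bound for the complexity.

\begin{corollary}\label{cor-algorithm}
The numbers $\SL(L)$ and $b(L)$ can be computed from $D$ in time $c^{O(c)}$ by enumerating schemes. Given $D$ and $n$, the problem of deciding whether $b(L)\leq n$ is in $\mathrm{NP}$.
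\end{corollary}

The next theorem compares $\iota$ with the index of Murasugi and Przytycki.

\begin{theorem}\label{thm-shallow}
A tight scheme with all depths at most $1$ has gain at most $\ind_-(D)$. In particular, if $\iota(D)$ and $\iota(D^*)$ are attained by such schemes, then $b(L)=s-\ind(D)$.
\end{theorem}

\subsection{A spiral normal form}

The ends of a chord $\gamma$ divide $\Gamma$ into two closed arcs. Denote by $\mathsf L(\gamma)$ the arc on the left of $\gamma$ and by $\mathsf R(\gamma)$ the arc on its right.

\begin{definition}
A scheme is \emph{spiral} if, for each $e$, the arcs $\mathsf L(\gamma)$ increase as $\gamma$ runs through the chords of $u_e$ from $x_{-q_e}$ to $x_{q_e}$.
\end{definition}

\begin{proposition}\label{prop-spiral}
Every tight scheme satisfies $w-s+2g\leq\SL(L)$. Equality holds for some tight spiral scheme.
\end{proposition}

The spiral condition is modeled on the holonomy condition of Colin, Giroux and Honda \cite{CGH} for minimal contact triangulations. The idea of playing nested curves on the projection sphere against the alternating property comes from Menasco \cite{Me}. In our setting, it shows that the slides which contribute to the gain form a forest with at most $s$ components. This is the source of the bounds in Theorem \ref{thm-main}.

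\subsection{Open problems and remarks}

We do not prove the Murasugi--Przytycki conjecture. By Theorem \ref{thm-shallow}, it would follow from an affirmative answer to the following question.

\begin{question}
Is $\iota(D)$ always attained by a tight scheme with all depths at most $1$?
\end{question}

Wu \cite{Wu} asked for a criterion for the sharpness of his inequalities. Theorem \ref{thm-main} suggests a concrete form of this problem.

\begin{question}
Can the colored Morton--Franks--Williams bounds of an alternating link be described in terms of schemes?
\end{question}

\subsection{Organization of this paper}

Section \ref{sec-convex} collects the facts about convex surfaces that we use. Proposition \ref{prop-spiral} is proved in Section \ref{sec-spiral}. The remaining two sections are combinatorial. We deduce Theorem \ref{thm-main} and Corollary \ref{cor-algorithm} in Section \ref{sec-formula}, and prove Theorem \ref{thm-shallow} in Section \ref{sec-shallow}.

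\section{Convex Spheres and Bypasses}\label{sec-convex}

We use the theory of convex surfaces of Giroux \cite{Gi}, in the form given in \cite{Ho1,Ho2,EH}. For a Legendrian link, write $sl=tb-rot$. This is the self linking number of its positive transverse push-off. Every transverse link is such a push-off. A negative stabilization preserves $sl$, and a positive one lowers it by $2$. Legendrian links may have corners, which are rounded as usual.

\subsection{Diagrams on a convex sphere}

Let $B$ be a tight contact ball with convex boundary $S$, viewed from outside. The dividing set $\Gamma$ of $S$ is connected, and $B$ embeds in the standard $S^3$ \cite{El}.

Draw $D$ on $S$. If $\Gamma$ meets every region of $D$, then the graph $D$ can be made Legendrian, by the Legendrian realization principle. Pushing the understrands slightly into $B$ gives a Legendrian representative $\Lambda_D$ of $L$.

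\begin{lemma}\label{lem-planar}
$sl(\Lambda_D)=w+s-2P(\Gamma)$.
\end{lemma}

\begin{proof}
We use the formulas of Kanda \cite{Ka}. Suppose that the Seifert circle $C$ meets $\Gamma$ in $2n_C$ points. Then $tb(\Lambda_D)=w-\sum_Cn_C$. Oriented smoothing of Legendrian double points preserves the total rotation number, and
\[
rot(C)=\chi(\Delta_C\cap R_+)-\chi(\Delta_C\cap R_-)=2p(C)-1-n_C.
\]
The lemma follows by subtraction.
\end{proof}

\begin{lemma}\label{lem-local}
The following moves, performed away from the crossings, change $P(\Gamma)$ as stated.
\begin{enumerate}[1.]
\item Creating a bigon between $\Gamma$ and an edge of $D$ adds $1$ if the bigon lies in $R_+$ on the left of the edge, or in $R_-$ on its right. Otherwise it adds $0$.
\item A lower slide along an arc of an edge subtracts $1$ if the middle point is an exit, and $0$ if it is an entry.
\item An upper slide along an arc of an edge subtracts $1$ if the middle point is an entry, and $0$ if it is an exit.
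\end{enumerate}
\end{lemma}

\begin{proof}
Each move preserves $\chi(R_+)$ inside its support. So only the term of the Seifert circle $C$ containing the edge can change. In Part 1, the first kind of bigon is a new component of $\Delta_C\cap R_+$, and creating the second kind cuts this set along an arc. The other two kinds do not change its topology.

On the left of the arc, a lower slide joins the two regions adjacent to the strip between $\ell_2$ and $\ell_3$. They lie in $R_+$ exactly when the middle point is an exit. An upper slide joins the two regions adjacent to the strip between $\ell_1$ and $\ell_2$. They lie in $R_+$ exactly when the middle point is an entry.
\end{proof}

\subsection{Bypasses}\label{subsec-bypass}

Let $\alpha\subset S$ be a Legendrian arc that meets $\Gamma$ at its ends and at one interior point. We need three standard facts.

\begin{enumerate}[(B1)]
\item Attaching a bypass along $\alpha$ from inside $B$ changes $\Gamma$ by the lower slide. Attaching one from outside changes it by the upper slide.
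\item If a slide keeps $\Gamma$ connected, then the corresponding bypass is trivial. It exists in an invariant collar of $S$, and attaching it preserves tightness.
\item A bypass attachment is a layer $S\times[0,1]$ that is invariant away from $\alpha$. Let $u$ be a Legendrian arc with ends on $\Gamma$ and with $\alpha$ in its interior. The wall $u\times[0,1]$ can be taken convex, with one dividing arc joining the two chords of $\alpha$ and all others crossing the layer. Conversely, suppose that a convex surface in $B$ meets $S$ along $u$ and has a boundary-parallel dividing arc joining the two chords of $\alpha$. Then $S$ has such a collar in $B$, and the surface meets it in the wall.
\end{enumerate}

If $\Gamma$ is connected, then outside the neighborhood of $\alpha$ its arcs are either $\ell_1\ell_2$, $r_2r_3$, $\ell_3r_1$ or $r_1r_2$, $\ell_2\ell_3$, $r_3\ell_1$. This proves the following.

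\begin{lemma}\label{lem-dichotomy}
Let $\gamma,\gamma'$ be the chords of $\alpha$, in order. Exactly one of the two slides along $\alpha$ keeps $\Gamma$ connected. If it is the lower one, then $\mathsf L(\gamma)\subset\mathsf L(\gamma')$.
\end{lemma}

\section{Proof of the Spiral Normal Form}\label{sec-spiral}

\subsection{Configurations}

Call a point of $\Gamma$ on the understrand of $e$ \emph{good} if it is an exit and $e$ is negative, or if it is an entry and $e$ is positive. Every chord has exactly one good end.

\begin{definition}
A \emph{configuration} consists of a tight ball $B$ with convex boundary $S$, a drawing of $D$ on $S$, and disjoint convex disks $F_e\subset B$, one for each crossing, such that:
\begin{enumerate}[1.]
\item $\partial F_e$ is the union of two Legendrian arcs $u_e=F_e\cap S$ and $t_e$. The arc $u_e$ is an arc of the understrand through $e$, with ends on $\Gamma$ and through no other crossing.
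\item Near $S$, the disk $F_e$ is tangent to the contact vector field transverse to $S$. So its dividing set has one endpoint on each chord of $u_e$.
\item The dividing arcs starting on the first and last chords of $u_e$ end on $t_e$.
\item The good end of the chord containing $e$ is an interior point of $u_e$.
\end{enumerate}
A dividing arc of $F_e$ with both ends on $u_e$ is called an \emph{arch}. An arch encloses an odd number of points of $u_e\cap\Gamma$. It is \emph{essential} if the first of these points is an exit. The \emph{gain} of the configuration is given by \eqref{eq-gain}, with $\kappa_e$ the number of essential arches of $F_e$.
\end{definition}

\begin{lemma}\label{lem-value}
Suppose that all of $D$ is Legendrian in a configuration of gain $g$. Let $\Lambda$ be obtained from $D$ by replacing each $u_e$ by $t_e$. Then $sl(\Lambda)\leq w-s+2g$, with equality if no dividing arc has both ends on some $t_e$.
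\end{lemma}

\begin{proof}
Start with $\Lambda_D$ and move $u_e$ across $F_e$, as in \cite{EH}. By tightness, $F_e$ has no closed dividing curves. Passing the arches, from the innermost outward, gives a sequence of destabilizations. After these, $t_e$ is obtained by a Legendrian isotopy and one stabilization for each dividing arc with both ends on $t_e$.

The sign of a destabilization is determined by the sign of the region just inside the arch, that is, by whether the arch is essential. To identify it, apply Lemma \ref{lem-planar} to a simple closed curve before and after a lower slide along it. By Lemma \ref{lem-local}, an essential arch raises $sl$ by $2$, and any other arch preserves $sl$. Now use Lemma \ref{lem-planar} for $\Lambda_D$.
\end{proof}

\begin{lemma}\label{lem-realize}
Suppose that the slides of a scheme of gain $g$ can all be performed, one crossing after another, so that the curve stays connected. Then $L$ has a Legendrian representative with $sl=w-s+2g$.
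\end{lemma}

\begin{proof}
Every corner of every region of $D$ is adjacent to an edge containing one of the points $x_{\pm1}$. So $\Gamma$ meets every region, and we can make $D$ Legendrian on $S$. By (B2), the slides are realized by successive bypass layers in a collar of $S$ in $B$. Let $F_e$ be the union of the walls under $u_e$. By (B3), this gives a configuration in which $F_e$ has $q_e$ nested arches, and all other dividing arcs run from $u_e$ to $t_e$. The $i$-th arch is essential exactly when $x_{i-1}$ is an exit. Apply Lemma \ref{lem-value}.
\end{proof}

\begin{lemma}\label{lem-exist}
There is a configuration with $w-s+2g\geq\SL(L)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a Legendrian representative with $sl(\Lambda)=\SL(L)$. Choose a point on each edge of $D$. These points cut $D$ into overpasses and underpasses $u_e$. After a smooth isotopy of the projection sphere $S=\partial B$, the link $\Lambda$ meets $S$ exactly in the overpasses. The rest of $\Lambda$ consists of arcs $t_e\subset B$, and the curves $t_e\cup u_e$ bound disjoint disks $F_e$.

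Use the standard neighborhood of each overpass to twist $S$ around it and to put corners in $\Lambda$ at its ends. In this way, we arrange that $S$ is convex near the overpass, that the overpass consists of three chords with its crossing on the middle one, and that $\Lambda$ leaves $S$ along the contact vector field. Stabilize each $t_e$ negatively until its twisting relative to $F_e$ is negative. This preserves $sl$. Keeping neighborhoods of the overpasses fixed, approximate the two halves of each $u_e$ by Legendrian arcs with negative twisting. Then $S$ and the disks can be made convex, with Conditions 1 and 2 satisfied.

Finally, push the first and last chords of each overpass slightly into $B$ along the contact vector field. This is a Legendrian isotopy of $\Lambda$. Add these chords to the adjacent arcs $u_e$, and add the thin rectangles under them to the disks $F_e$. Now Conditions 3 and 4 hold too, and Lemma \ref{lem-value} gives the inequality.
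\end{proof}

\subsection{Proof of Proposition \ref{prop-spiral}}

From now on, only the arcs $u_e$ need to be Legendrian. In particular, we are free to redraw the overpasses.

\begin{lemma}\label{lem-shift}
Moving the crossing $e$ along $u_e$ past a good point, by pushing a finger of the overpass across $\Gamma$, does not change $P(\Gamma)$.
\end{lemma}

\begin{proof}
At a negative crossing, the understrand passes from the left of the overstrand to its right. So moving $e$ forward past an exit creates a bigon in $R_-$ on the left of the overpass. Moving it backward past an exit creates a bigon in $R_+$ on the right. For a positive crossing and an entry, both the sides and the signs are interchanged. In all cases, Part 1 of Lemma \ref{lem-local} gives no change.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-spiral}]
The inequality follows from Lemma \ref{lem-realize}. Among the configurations given by Lemma \ref{lem-exist}, choose one with the fewest arches.

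Consider an innermost arch of $F_e$. It joins two chords with a common end $x$. We claim that $e$ lies on one of these chords and that $x$ is good. If $e$ lies on neither, remove from $B$ the bypass layer given by (B3). This deletes the arch and performs a lower slide away from the crossings. By Lemma \ref{lem-local}, $P(\Gamma)$ and $\kappa_e$ drop by the same amount. So the gain is unchanged, which contradicts minimality. If $e$ lies on one of the two chords and $x$ is not good, then the other end of that chord is good. By Condition 3, that end is interior to $u_e$. Move $e$ past it using Lemma \ref{lem-shift}, and we are back in the first case. This proves the claim.

So $F_e$ has at most one innermost arch, and its arches are nested. Let $q_e$ be their number. Let $x_0$ be the good end of the chord containing $e$, and number the points of $u_e\cap\Gamma$ consecutively. The $i$-th arch joins the chords $[x_{-i},x_{-i+1}]$ and $[x_{i-1},x_i]$. By Conditions 3 and 4, the points $x_{\pm(q_e+1)}$ exist. Shortening each $u_e$ to the arc between them gives a scheme with the same gain. The disks $F_e$ are disjoint, so we can attach the first $j_e$ bypasses in each of them for any choice of the $j_e$. The result is a convex sphere in the tight ball $B$, so its dividing set is connected. Thus the scheme is tight.

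It remains to show that it is spiral. By Lemma \ref{lem-dichotomy}, we need that the lower slide along $\alpha=[x_{j-1},x_{j+1}]$ keeps $\Gamma$ connected whenever $|j|<q_e$. For $j=0$, this follows from tightness. Suppose that it fails for some $j>0$. Then the upper slide along $\alpha$ keeps $\Gamma$ connected. By Lemma \ref{lem-shift}, we may place $e$ on the chord $[x_{-1},x_0]$, away from $\alpha$. Attach the trivial bypass along $\alpha$ to the outside of $B$, and extend the disks by the walls. This is again a configuration.

By (B3), the $j$-th and $(j+1)$-st arches have merged into a single arch enclosing only $x_{-j}$. Exactly one of the two old arches was essential. The new arch is essential exactly when $x_j$ is an exit. So $\kappa_e$ drops by $1$ if $x_j$ is an entry, and is unchanged otherwise. By Part 3 of Lemma \ref{lem-local}, the same is true of $P(\Gamma)$. We have kept the gain and reduced the number of arches, a contradiction. For $j<0$, the argument is the same with $e$ placed on $[x_0,x_1]$.
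\end{proof}

\section{Proof of the Formula for the Braid Index}\label{sec-formula}

\subsection{The forest of a spiral scheme}\label{subsec-forest}

Since $D$ is alternating, each of its edges is either \emph{descending}, running from an overcrossing to an undercrossing, or \emph{ascending}. Seifert's smoothing joins the incoming understrand to the outgoing overstrand. So all edges of a Seifert circle are of the same kind.

Define the \emph{home disk} of a descending circle to be the disk on its left, and its \emph{pieces} to be the components of the intersection of this disk with $R_+$. For an ascending circle, use the disk on its right and $R_-$.

In a scheme, each Seifert circle $C$ meets $\Gamma$, say in $2n$ points. Then $C$ cuts $R_+$ into $n+1$ regions, and $\Gamma$ cuts the disk on the right of $C$ into $n+1$ regions. Hence exactly $p(C)$ of the latter lie in $R_-$. So $C$ has $p(C)$ pieces in either case, and there are $P(\Gamma)$ pieces in total.

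Fix a crossing $e$ and an index $1\leq i\leq q_e$ such that $x_{i-1}$ is an exit. Then $x_{-i}$ is an entry on a descending circle, and $x_i$ is an entry on an ascending circle. Let $\gamma^+$ be the chord of the first circle that starts at $x_{-i}$, and $\gamma^-$ the chord of the second circle that ends at $x_i$. Join the piece on the left of $\gamma^+$ to the piece on the right of $\gamma^-$ by an abstract edge, called a \emph{rung at $e$}. To these two ends of the rung, assign the arcs
\[
I^+=\mathsf L(\gamma^+),\qquad I^-=\mathsf R(\gamma^-).
\]
There are $\kappa_e$ rungs at $e$, and distinct rungs use distinct chords.

\begin{lemma}\label{lem-disjoint}
In a spiral scheme, the arc $I^+$ of any rung at $e$ and the arc $I^-$ of any rung at $e$ have disjoint interiors.
\end{lemma}

\begin{proof}
For $i\geq2$, the chords $\gamma^+$ and $\gamma^-$ are the chords $[x_{-i},x_{-i+1}]$ and $[x_{i-1},x_i]$ of $u_e$. For $i=1$, the crossing is negative, so the overstrand passes from the right of $u_e$ to its left. If $e$ lies on $[x_{-1},x_0]$, then $\gamma^+$ leaves this chord at $e$ and stays on its left. If $e$ lies on $[x_0,x_1]$, then $\gamma^-$ joins this chord from its right. So, in all cases,
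\[
I^+\subset\mathsf L([x_{-i},x_{-i+1}]),\qquad I^-\subset\mathsf R([x_{i-1},x_i]).
\]
A chord before $x_0$ precedes every chord after $x_0$. So the lemma follows from the spiral condition.
\end{proof}

\begin{proposition}\label{prop-forest}
In a spiral scheme of gain $g$, the pieces and rungs form a forest with $s-g$ components. Each component has at most one rung at each crossing. In particular, $\kappa_e\leq s-g$.
\end{proposition}

\begin{proof}
Consider a walk along rungs $\rho_1,\dots,\rho_k$ with $k\geq2$ and $\rho_{j+1}\neq\rho_j$. Let $A_j$ and $Z_j$ be the arcs assigned to the initial and final ends of $\rho_j$. By Lemma \ref{lem-disjoint}, $Z_j\subset\overline{\Gamma\setminus A_j}$.

The arcs $Z_j$ and $A_{j+1}$ come from distinct chords on the boundary of one piece. Each lies on the side of its chord that contains the piece. So the closures of their complements are disjoint, and
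\[
Z_{j+1}\subset\overline{\Gamma\setminus A_{j+1}}\subset\operatorname{int}Z_j .
\]
The arcs $Z_j$ therefore shrink strictly, and there is no cycle. The number of components is $P(\Gamma)-\sum_e\kappa_e=s-g$.

The same inclusions give $Z_k\subset\overline{\Gamma\setminus A_k}\subset\operatorname{int}Z_1$. So $Z_1$ has interior points in common with both $Z_k$ and $A_k$. By Lemma \ref{lem-disjoint}, $\rho_1$ and $\rho_k$ are not at the same crossing.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main} and Corollary \ref{cor-algorithm}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The formula for $\SL(L)$ follows from Proposition \ref{prop-spiral}. The formula for $b(L)$ then follows from \eqref{eq-jones}.

Among the tight spiral schemes of gain $\iota(D)$, choose one that minimizes $N=\#(\Gamma\cap D)$. Yamada's bound gives $\iota(D)\geq0$. So, by Proposition \ref{prop-forest} and \eqref{eq-gain},
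\[
\kappa_e\leq s,\qquad P(\Gamma)\leq s(c+1).
\]

We claim that $\Gamma$ forms only $O(c)$ empty bigons with the edges of $D$. A bigon disjoint from the arcs $u_e$ could be removed without increasing $P(\Gamma)$, contrary to the choice of $N$. Among the chords from $x_{-q_e}$ to $x_{q_e}$, the spiral condition allows only the first and the last to bound an empty bigon. This leaves at most six chords for each crossing, which proves the claim.

The Seifert circles cut $R_+$ into regions. Let $T$ be the dual tree. It has $N/2$ edges. The chord bounding a leaf of $T$ either passes through a smoothed crossing or bounds an empty bigon. So $T$ has $O(c)$ leaves, and hence $O(c)$ vertices of degree other than $2$.

For a vertex $v$ of $T$, let $\omega(v)\in\{0,\dots,s\}$ be the number of disks $\Delta_C$ that contain its region. Then $\omega$ changes by $\pm1$ along each edge, and
\[
P(\Gamma)=\sum_v\omega(v)-\sum_{vv'\in E(T)}\min\{\omega(v),\omega(v')\}=\sum_{t\geq1}\chi(T_t),
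\]
where $T_t$ is the subforest spanned by the vertices with $\omega\geq t$. Each local maximum of $\omega$ is a component of some $T_t$. So there are at most $P(\Gamma)$ local maxima. Cut $T$ at these and at all vertices of degree other than $2$. We get $O(sc)$ paths with no interior local maximum, and each has length at most $2s$. Thus $N=O(s^2c)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-algorithm}]
Since $s\leq c+1$, the scheme chosen above has polynomial size. The gain of a scheme and the hypothesis of Lemma \ref{lem-realize} can be checked in polynomial time. By Lemma \ref{lem-realize} and \eqref{eq-jones}, schemes on $D$ and $D^*$ that pass this check and have total gain at least $s-n$ certify that $b(L)\leq n$. By Theorem \ref{thm-main}, such a certificate exists whenever $b(L)\leq n$.

In each region of $D$, the curve $\Gamma$ is a non-crossing matching of the boundary points. An arc joining consecutive points either cuts off a corner or bounds an empty bigon. So the scheme above has $O(c)$ such arcs in total. Written as words in parentheses, the matchings therefore consist of $O(c)$ runs, each of length at most $N$. The scheme is thus described by $O(c)$ integers of polynomial size, and it suffices to check $c^{O(c)}$ candidates.
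\end{proof}

\section{Proof of the Comparison with the Murasugi--Przytycki Index}\label{sec-shallow}

\subsection{Identifying two vertices}

Consider a bipartite graph with edge weights $\pm1$. Its negative edges are cyclically independent exactly when every cycle has positive weight. All paths and cycles below are simple. We use two known theorems.

\begin{theorem}[Seb\H{o} \cite{Se}]\label{thm-sebo}
Suppose that a connected bipartite graph with weights $\pm1$ has no cycle of negative weight. Fix a vertex $v_0$, and let $\lambda(v)$ be the least weight of a path from $v_0$ to $v$. Then $\lambda$ changes by $\pm1$ along each edge. Let $K$ be a component of the subgraph spanned by $\{\lambda\leq i\}$, and $\delta K$ the set of edges leaving $K$. Then $\delta K$ contains exactly one negative edge if $v_0\notin K$, and none if $v_0\in K$.
\end{theorem}

\begin{theorem}[Yeo \cite{Yeo}]\label{thm-yeo}
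Suppose that every cycle of an edge-colored graph has two consecutive edges of the same color. Then there is a vertex $z$ such that each component of the complement of $z$ is joined to $z$ by edges of at most one color.
\end{theorem}

\begin{lemma}\label{lem-identify}
Suppose that every cycle of a bipartite graph $G$ with weights $\pm1$ has positive weight. Let $u\neq u'$ be vertices in the same class such that no $u$--$u'$ path has negative weight. Then, after making at most one negative edge positive, we can identify $u$ with $u'$ and keep all cycles positive.
\end{lemma}

\begin{proof}
We may assume that $G$ is connected and has $u$--$u'$ paths of weight $0$. It suffices to find a negative edge common to all of them.

Identify $u$ and $u'$ to a vertex $v_0$ and apply Theorem \ref{thm-sebo}. The cuts $\delta K$ partition the edges, and a cycle has non-negative weight in each of them. Let $K_0$ be the component of $\{\lambda\leq0\}$ containing $v_0$. Let $K_1,K_2,\dots$ be the components of $\{\lambda\leq-1\}$ inside $K_0$, and $e_i$ the negative edge of $\delta K_i$. A cycle of weight $0$ through $v_0$ has weight $0$ in each cut. So it stays in $K_0$, and it meets each $\delta K_i$ either not at all or in $e_i$ and one positive edge.

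Let $a\in K_i$ have $\lambda(a)=-1$. The only cut separating $a$ from $v_0$ is $\delta K_i$. So a shortest path from $v_0$ to $a$ meets $\delta K_i$ only in $e_i$, and has weight $0$ in every other cut. Its part inside $K_i$ is therefore a path of weight $0$ from the end of $e_i$ to $a$.

Form an edge-colored graph $H$ on the vertices of $K_0$ with $\lambda=0$, separating $u$ from $u'$ again. For each positive edge $f$ of $\delta K_i$, join the outer ends of $e_i$ and $f$ by an edge of color $i$. Call a path or cycle \emph{rainbow} if its colors are distinct. By the above, each $u$--$u'$ path of weight $0$ gives a rainbow path in $H$, and each rainbow cycle in $H$ gives a cycle of weight $0$ in $G$. So $H$ has no rainbow cycle. Edges of the same color share a vertex, so every cycle of $H$ has two consecutive edges of the same color.

Let $H'$ be a block of the union of all rainbow $u$--$u'$ paths. All these paths cross $H'$ between the same two vertices. By Theorem \ref{thm-yeo}, some vertex $z$ meets only one color $i$ in $H'$. An interior vertex of a rainbow path in $H'$ meets two colors, so $z$ is one of those two vertices. Hence every rainbow $u$--$u'$ path uses the color $i$, and $e_i$ is the required edge.
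\end{proof}

\subsection{Proof of Theorem \ref{thm-shallow}}

\begin{proof}[Proof of Theorem \ref{thm-shallow}]
Let $A$ be the set of negative crossings of depth $1$. The gain is $\#A-(P(\Gamma)-s)$.

A negative crossing lies on the right of its descending circle and on the left of its ascending circle. So it lies outside both home disks. It follows that circles connected through negative crossings have disjoint home disks.

We draw a weighted graph $G'$ whose vertices are the pieces. The curve $\Gamma$ cuts each home disk into regions, which form a tree. Root this tree at a piece. The edges of $G'$ are of three kinds.
\begin{enumerate}[1.]
\item Join each piece other than a root to its grandparent by an edge of weight $2$, crossing $\Gamma$ twice. There are $P(\Gamma)-s$ such edges, and they form a tree in each home disk.
\item A negative crossing $e\notin A$ is adjacent to one region in each of its two home disks. Exactly one of these regions is a piece. Join it through $e$ to the parent of the other by an edge of weight $1$, crossing $\Gamma$ once.
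\item For $e\in A$, take the rung at $e$, with weight $-1$. Draw it in a thin neighborhood of $[x_{-1},x_1]$, from the left of the first chord to the right of the second, crossing $\Gamma$ once.
\end{enumerate}
In a region that is not a piece, all edges of the first two kinds lead to the parent. So each component of $G'$ can be drawn without crossings, and with only the rung at $e$ meeting the support of the slide at $e$, for each of its crossings $e\in A$.

Let $\gamma$ be an oriented cycle of $G'$ and $\bar\gamma$ its reverse. Suppose that $\gamma$ crosses $\Gamma$ at $2n$ points. Then
\[
p(\gamma)+p(\bar\gamma)=n+1.
\]
Suppose that $\gamma$ traverses $a$ rungs from the descending circle to the ascending one, and $\bar a$ rungs in the other direction. At each of the first $a$ rungs, the ends $\ell_2,\ell_3,r_3$ lie on the left of $\gamma$. The slide there joins the two parts of $R_+$ on that side, so it lowers $p(\gamma)$ by $1$. Perform these $a$ slides. By tightness, the new curve is connected, and it still meets $\gamma$. So $p(\gamma)-a\geq1$. In the same way, $p(\bar\gamma)-\bar a\geq1$. Therefore the weight of $\gamma$ is
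\[
2n-2(a+\bar a)\geq2 .
\]

Regard each edge of weight $2$ as a path of two positive edges. Then $G'$ is bipartite and all its cycles are positive. Delete an edge $uu'$ of weight $2$. No remaining $u$--$u'$ path is negative. By Lemma \ref{lem-identify}, we can identify $u$ with $u'$ at the cost of at most one negative edge. After doing this for all $P(\Gamma)-s$ edges of weight $2$, we arrive at the subgraph of the Seifert graph formed by the negative crossings. The edges that still have weight $-1$ are cyclically independent. Hence
\[
\ind_-(D)\geq\#A-(P(\Gamma)-s).
\]
The last assertion follows from Theorem \ref{thm-main} and \eqref{eq-MP}, since $\ind_-(D^*)=\ind_+(D)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CGH} V. Colin, E. Giroux, K. Honda, \emph{Finitude homotopique et isotopique des structures de contact tendues}, Publ. Math. IH\'ES 109 (2009).

\bibitem{DEHL} Y. Diao, C. Ernst, G. Hetyei, P. Liu, \emph{A diagrammatic approach for determining the braid index of alternating links}, arXiv:1901.09778.

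\bibitem{DHL} Y. Diao, G. Hetyei, P. Liu, \emph{The braid index of reduced alternating links}, arXiv:1701.07366.

\bibitem{DP} I. Dynnikov, M. Prasolov, \emph{Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions}, Trans. Moscow Math. Soc. (2013).

\bibitem{El} Y. Eliashberg, \emph{Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem{EH} J. Etnyre, K. Honda, \emph{Knots and contact geometry I: torus knots and the figure eight knot}, J. Symplectic Geom. 1 (2001).

\bibitem{FW} J. Franks, R. Williams, \emph{Braids and the Jones polynomial}, Trans. Amer. Math. Soc. 303 (1987).

\bibitem{Gi} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem{Ho1} K. Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).

\bibitem{Ho2} K. Honda, \emph{Gluing tight contact structures}, Duke Math. J. 115 (2002).

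\bibitem{Ito} T. Ito, \emph{A quantitative Birman--Menasco finiteness theorem and its application to crossing number}, arXiv:2010.12150.

\bibitem{Ka} Y. Kanda, \emph{On the Thurston--Bennequin invariant of Legendrian knots and non exactness of Bennequin's inequality}, Invent. Math. 133 (1998).

\bibitem{LM} D. LaFountain, W. Menasco, \emph{Embedded annuli and Jones' conjecture}, Algebr. Geom. Topol. 14 (2014).

\bibitem{Me} W. Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984).

\bibitem{Mo} H. Morton, \emph{Seifert circles and knot polynomials}, Math. Proc. Cambridge Philos. Soc. 99 (1986).

\bibitem{Mu} K. Murasugi, \emph{On the braid index of alternating links}, Trans. Amer. Math. Soc. 326 (1991).

\bibitem{MP} K. Murasugi, J. Przytycki, \emph{An index of a graph with applications to knot theory}, Mem. Amer. Math. Soc. 106 (1993), no. 508.

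\bibitem{Se} A. Seb\H{o}, \emph{Undirected distances and the postman-structure of graphs}, J. Combin. Theory Ser. B 49 (1990).

\bibitem{St} A. Stoimenow, \emph{Diagram genus, generators and applications}, arXiv:1101.3390.

\bibitem{Tr1} P. Traczyk, \emph{On the index of graphs: index versus cycle index}, Kobe J. Math. 8 (1991).

\bibitem{Tr2} P. Traczyk, \emph{On the index of graphs: MP-moves}, J. Knot Theory Ramifications 20 (2011).

\bibitem{Wu} H. Wu, \emph{Colored Morton-Franks-Williams inequalities}, arXiv preprint, February 2011.

\bibitem{Ya} S. Yamada, \emph{The minimal number of Seifert circles equals the braid index of a link}, Invent. Math. 89 (1987).

\bibitem{Yeo} A. Yeo, \emph{A note on alternating cycles in edge-coloured graphs}, J. Combin. Theory Ser. B 69 (1997).

\end{thebibliography}

\end{document}
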